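\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\X{\mathbb X}
\def\A{\mathcal A}\def\B{\mathcal B}\def\M{\mathcal M}
\def\1{\mathbf 1}\def\f{\mathbf f}\def\e{\mathbf e}\def\n{\mathbf n}
\def\h{\mathfrak h}\def\q{\mathfrak q}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\sh}{sh}

\begin{document}
\title{The range of extrapolation for the bilinear Hilbert transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the parameters for which limited range extrapolation on Banach function spaces applies to the bilinear Hilbert transform. The operator is bounded on all pairs of spaces attached to $(r_1,r_2,s)$, or equivalently for all weights in $A_{\vec p,(\vec r,s)}$, if and only if $1/r_1+1/r_2+1/s'\le2$. The same holds for its maximal truncation and for the bilinear maximal function. The threshold is unchanged for translation invariant spaces, although every single average is bounded on them. When one input is in $L^\infty$, we characterize the Banach function spaces on which the operator is bounded; for weighted Lebesgue spaces the condition is $A_p$. We also show that Muckenhoupt's criterion by averaging operators fails for this operator. The positive results come from a sparse bound whose open range of exponents is optimal. Its proof combines a weighted matrix energy with a regularity decomposition of sparse sets.
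\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Extrapolation turns weighted Lebesgue estimates into estimates on other spaces. Its multilinear form for the classes $A_{\vec p,(\vec r,s)}$ is due to Li, Martell and Ombrosi \cite{LMO} and to Nieraeth \cite{Nie19}, and Cao \cite{Cao} has recently carried it to arbitrary Banach function spaces. For bilinear Calder\'on--Zygmund operators one may take $\vec r=(1,1)$ and $s=\infty$, and Cao's hypothesis on the spaces is then also necessary. The main reason for allowing other parameters is the bilinear Hilbert transform
\[
BH(f_1,f_2)(x):=\mathrm{p.v.}\int_\R f_1(x-z)f_2(x+z)\,\frac{dz}z .
\]
What extrapolation says about $BH$ depends on which $(\vec r,s)$ may be used, and this set has not been known.

Write $r_0:=s'$. The available input is the sparse bound of Culiuc, Di Plinio and Ou \cite{CDO}, which requires
\begin{equation}\label{eq:old}
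\frac1{\min\{r_0,2\}}+\frac1{\min\{r_1,2\}}+\frac1{\min\{r_2,2\}}<2 .
\end{equation}
By an example of Lacey \cite{Lac}, this range is optimal for the class of multipliers of Muscalu, Tao and Thiele \cite{MTT}, which contains $BH$. It therefore cannot be enlarged by an argument that takes absolute values of wave packet coefficients. The same obstruction gives the restriction $p>2/3$ in the theorems of Lacey and Thiele \cite{LT} and Lacey \cite{Lac}. See \cite{DT,Hu} for the behavior at $p=2/3$ and \cite{AG} for the failure at $p=1/2$. For $BH$ itself the evident constraint is weaker. A single scale is a convolution, so Young's inequality forces $\sum_j1/r_j\le2$. We show that there is no other constraint.

\subsection{Main theorems}
We treat $BH$ together with
\begin{align*}
BH^*(f_1,f_2)(x)&:=\sup_{0<a<b}\Big|\int_{a<|z|<b}f_1(x-z)f_2(x+z)\frac{dz}z\Big|,\\
BM(f_1,f_2)&:=\sup_{t>0}A_t(f_1,f_2),\qquad A_t(f_1,f_2)(x):=\frac1t\int_{|z|<t}|f_1(x-z)f_2(x+z)|\,dz .
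\end{align*}
All inequalities are understood for $f_1,f_2\in L_c^\infty(\R)$. Call a pair $(\X_1,\X_2)$ of Banach function spaces over $\R$ \emph{$(\vec r,s)$-admissible} if it satisfies the hypothesis of \cite{Cao}, namely
\[
\M_{2r_1,2r_2,(2s)'}:\X_1^{1/2}\times\X_2^{1/2}\times\big((\X_1\X_2)^{1/2}\big)'\to L^1 .
\]
The remaining definitions are in Section~\ref{sec:pre}. The first result identifies the range of extrapolation.

\begin{theorem}\label{thm:main}
Let $r_1,r_2\in[1,\infty)$ and $s\in(1,\infty]$ with $\frac1s<\frac1{r_1}+\frac1{r_2}$, let $r_0=s'$, and let $T\in\{BH,BH^*,BM\}$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\frac1{r_0}+\frac1{r_1}+\frac1{r_2}\le2$.
\item[(b)] $T:\X_1\times\X_2\to\X_1\X_2$ for every $(\vec r,s)$-admissible pair.
\item[(c)] For some, or equivalently every, $\vec p$ with $(\vec r,s)\prec\vec p$, one has $T:L^{p_1}_{w_1}\times L^{p_2}_{w_2}\to L^p_{w_1w_2}$ for all $\vec w\in A_{\vec p,(\vec r,s)}$.
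\item[(d)] $\|f_0T(f_1,f_2)\|_{L^1}\lesssim\prod_j\|f_j\|_{\X_j}$ whenever $\X_0,\X_1,\X_2$ are translation invariant Banach function spaces such that $\|f_0f_1f_2\|_{L^1}\lesssim\prod_j\|f_j\|_{\X_j}$ and each $M_{r_j}$ is bounded on $\X_j$.
\end{enumerate}
\end{theorem}

On the spaces in (d) the averages $A_t$ are uniformly bounded by Minkowski's inequality. The obstruction in that case comes from the sum over scales.

The sufficiency of (a) rests on the following sparse bound.

\begin{theorem}\label{thm:sparse}
Let $r_0,r_1,r_2\in(1,\infty)$ with $\sum_j1/r_j<2$. Then
\[
\int_\R\big(BH^*(f_1,f_2)+BM(f_1,f_2)\big)|f_0|\,dx\lesssim\|\M_{r_0,r_1,r_2}(f_0,f_1,f_2)\|_{L^1}.
\]
If $\sum_j1/r_j>2$, the estimate fails for each of $BH$, $BH^*$ and $BM$.
\end{theorem}

With one bounded input we obtain a characterization of the spaces. It is a counterpart for $BH$ of \cite[Theorem 1.4]{Cao}.

\begin{theorem}\label{thm:char}
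For a Banach function space $\X$ over $\R$ the following are equivalent:
\begin{enumerate}
\item[(a)] $BH:\X\times L^\infty\to\X$;
\item[(b)] $BH^*:\X\times L^\infty\to\X$;
\item[(c)] $M$ is bounded on $\X$ and on $\X'$.
\end{enumerate}
In particular, for $1<p<\infty$, $BH:L^p(w)\times L^\infty\to L^p(w)$ if and only if $w\in A_p$.
\end{theorem}

Here $r_0$ and $r_1$ must both be close to $1$, which \eqref{eq:old} never allows. For general pairs of weights, testing on averages does not suffice.

\begin{theorem}\label{thm:noMuck}
Let $1<p_1,p_2,p<\infty$ with $\frac1p=\frac1{p_1}+\frac1{p_2}$. There are weights $w_1,w_2$ such that the averages $A_t$ are uniformly bounded from $L^{p_1}_{w_1}\times L^{p_2}_{w_2}$ to $L^p_{w_1w_2}$, while $BH$ is unbounded.
\end{theorem}

We do not characterize the individual pairs of weights for $BH$. We also do not decide whether Theorem~\ref{thm:sparse} holds when $\sum_j1/r_j=2$.

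\subsection{Applications}
The consequences of extrapolation now hold in the whole range (a).

\begin{theorem}\label{thm:app}
Let $(\vec r,s)$ be as in Theorem~\ref{thm:main} and satisfy {\rm(a)}. For every $(\vec r,s)$-admissible pair, all iterated commutators of $BH$ with $\mathrm{BMO}$ functions map $\X_1\times\X_2$ to $\X_1\X_2$. Moreover, $BH$, $BH^*$ and $BM$ map $L^{p_1}\times L^{p_2}$ to $L^p$ whenever $1<p_1,p_2\le\infty$ and $\frac1p=\frac1{p_1}+\frac1{p_2}>0$.
\end{theorem}

Admissible weighted Lorentz, variable Lebesgue and Morrey spaces are listed in \cite[Theorem 1.5]{Cao}.

Several ideas in the proof come from elsewhere. We view $BH$ as a case of the triangular Hilbert transform, as in \cite{KTZ}. That operator was recently bounded at the symmetric point in \cite{OAI}. To our knowledge the cubic trace energy of Section~\ref{sec:energy}, its monotonicity under the heat flow and the accompanying trace inequality are the method of that work, and we claim no novelty for them. Gaussian telescoping for entangled forms goes back to \cite{Dur}. We need a weighted and localized energy estimate, which we prove in full. Passing to rectangles on which a sparse set is spread, and measuring it there by grid norms, follows \cite{KM,KLM}. The counting argument is the usual one for sparse graphs, see \cite{CFZ}, and the cutoffs come from tent spaces \cite{CMS}. Our task is to run these arguments together over arbitrarily many scales.

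Section~\ref{sec:pre} fixes notation and records the quoted results. Section~\ref{sec:sparse} proves the sparse bound, assuming an energy inequality that is established in Section~\ref{sec:energy}. Theorems~\ref{thm:main}, \ref{thm:char} and \ref{thm:noMuck} are proved in Section~\ref{sec:spaces}, and Theorem~\ref{thm:app} in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
We write $\langle f\rangle_{I,r}=(|I|^{-1}\int_I|f|^r)^{1/r}$, $M_rf=\sup_I\langle f\rangle_{I,r}\1_I$, $M=M_1$, and
\[
\M_{r_0,r_1,r_2}(f_0,f_1,f_2)=\sup_I\prod_j\langle f_j\rangle_{I,r_j}\1_I ,
\]
with suprema over intervals. The $L^1$ norm of the last function is comparable to the supremum of the sparse forms $\sum_{I\in\mathcal S}|I|\prod_j\langle f_j\rangle_{I,r_j}$; see the proof of \cite[Theorem 1.4]{Cao}. Put $\|f\|_{L^p_w}=\|fw\|_{L^p}$ and $t_k=2^{-k}$. For a function $\varphi$ on $\R$ let $\varphi_t=t^{-1}\varphi(\cdot/t)$. We fix
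\[
\gamma(y)=(2\pi)^{-1/2}e^{-y^2/2},\qquad\varpi(y)=(1+|y|)^{-10}.
\]

\subsection{Weights and Banach function spaces}
As in \cite{Cao}, Banach function spaces are saturated and have the Fatou property. The associate space is $\X'$, the pointwise product is $\X_1\X_2$, and $\|f\|_{\X^{1/2}}=\||f|^2\|_\X^{1/2}$.

Given $\vec p=(p_1,p_2)\in[1,\infty]^2$, let $\frac1p=\frac1{p_1}+\frac1{p_2}$, $\frac1{p_0}=1-\frac1p$ and $b_j=\frac1{r_j}-\frac1{p_j}$. The relation $(\vec r,s)\prec\vec p$ means that $b_0,b_1,b_2>0$. With $w_0=(w_1w_2)^{-1}$, the class $A_{\vec p,(\vec r,s)}$ is then defined by
\[
[\vec w]:=\sup_I\prod_{j=0}^2\langle w_j^{-1}\rangle_{I,1/b_j}<\infty .
\]

\begin{lemma}\label{lem:known}
Let $(\vec r,s)\prec\vec p$, and let $T$ be bilinear, or nonnegative and bisublinear.
\begin{enumerate}
\item[(i)] If $\|f_0T(f_1,f_2)\|_{L^1}\lesssim\|\M_{r_0,r_1,r_2}(f_0,f_1,f_2)\|_{L^1}$, then $T:L^{p_1}_{w_1}\times L^{p_2}_{w_2}\to L^p_{w_1w_2}$ with norm $\lesssim[\vec w]^C$.
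\item[(ii)] If that norm is bounded by a nondecreasing function of $[\vec w]$, then $T:\X_1\times\X_2\to\X_1\X_2$ for all admissible pairs. For finite $p_1,p_2$, the pair $(L^{p_1}_{w_1},L^{p_2}_{w_2})$ is admissible if and only if $[\vec w]<\infty$.
\item[(iii)] For each $Q<\infty$ there are $\tilde r_j>r_j$, $j=0,1,2$, with $1/\tilde r_j>1/p_j$, such that all $\vec w$ with $[\vec w]\le Q$ have uniformly bounded characteristic with respect to $\vec p$ and the $\tilde r_j$.
\item[(iv)] If $M_r$ is bounded on $\X$, then so is $M_{\tilde r}$ for some $\tilde r>r$.
\item[(v)] If the Hilbert transform is bounded in the norm of $\X$ on $\X\cap L^\infty_c$, then $M$ is bounded on $\X$ and $\X'$.
\end{enumerate}
\end{lemma}

Part (i) is \cite[Corollary 2.15]{LMO} and \cite[Corollary 4.2]{Nie19}. Part (ii) is \cite[Theorems 1.1 and 1.5]{Cao}. Part (iii) is the reverse H\"older inequality, as in \cite[Section 2.3]{Cao}. Part (iv) is from \cite{LO}, and (v) is Rutsky's theorem as stated in \cite[Theorem 1.2]{Nie}.

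\subsection{Triangular forms}
Let $\Pi=\{x\in\R^3:x_0+x_1+x_2=0\}$ and $\e=(\frac13,\frac13,\frac13)$. Discs in $\Pi$ are denoted by $B(q,t)$. A \emph{kernel triple} $F=(F_0,F_1,F_2)$ consists of bounded real functions on $\R^3$, with $F_j$ independent of $x_j$. Given bounded functions $u_0,u_1,u_2\ge0$ on $\R$, define for $p\in\R^3$ and $q\in\Pi$
\begin{align*}
\lambda(F,u;p,t)&=\int_{\R^3}F_0F_1F_2\prod_iu_i(x_i)(\gamma')_t(x_i-p_i)\,dx,\\
\A(F,u;q,t)&=\int_{|n|\le1/4}|\lambda(F,u;q+nt\e,t)|\,dn .
\end{align*}
For a sequence $(F^k)$ of triples, it is understood that $F^k$ is used when $t\in(t_{k+1},t_k]$.

Let $\theta(x)=x_1-x_2$ and
\[
L_0x=x_1-x_2,\qquad L_1x=-x_0-2x_2,\qquad L_2x=x_0+2x_1 .
\]
Thus $(L_0x,L_1x,L_2x)=(\theta,\theta-z,\theta+z)$ with $z=x_0+x_1+x_2$. The form $L_j$ involves exactly the two variables other than $x_j$. Any two of the forms are independent. All three equal $\theta$ on $\Pi$ and vanish at $v=(-2,1,1)$. For $g\ge0$ and $\{i,j,l\}=\{0,1,2\}$,
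\begin{equation}\label{eq:push}
\iint g(L_jx)\varpi_t(x_i-q_i)\varpi_t(x_l-q_l)\,dx_i\,dx_l\lesssim(\varpi_t*g)(\theta(q)).
\end{equation}

A \emph{truncation} of a real function $f$ is a sequence $f^k(y)=f(y)\1_{J(y)}(k)$. Here $J(y)$ is a possibly empty interval of integers, depending measurably on $y$ and contained in a fixed finite set. For a triple of sequences $\f=(f_j^k)$ we write $\A(\f,u;q,t)$ for the expression above with $F_j^k=f_j^k\circ L_j$. If $u\equiv1$, it depends on $q$ only through $\theta=\theta(q)$, and we write $\A(\f;\theta,t)$.

\section{Sparse domination}\label{sec:sparse}

Theorem~\ref{thm:sparse} will follow from a local estimate of restricted type.

\begin{theorem}\label{thm:local}
Let $\varepsilon,\eta\in(0,1)$, and let $E_j\subset[-1,2]$ with $|E_j|\lesssim\delta_j\le1$. Let $\f$ be a triple of truncations of functions with $|f_j|\le\1_{E_j}$, and let $\Delta$ be the product of the two smallest $\delta_j$. There is an open set $O\subset\R$ with $|O|\le\eta$ such that
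\[
\int_0^1\!\!\int_0^1\1_{\{\dist(\theta,O^c)\le2t\}}\,\A(\f;\theta,t)\,d\theta\,\frac{dt}t\lesssim_\varepsilon\eta^{-1}\Delta^{1-\varepsilon}.
\]
\end{theorem}

\begin{proof}[{\bf Proof of the estimate in Theorem~\ref{thm:sparse}}]
We may take all $f_j\in L_c^\infty$ real. Write $\M=\M_{r_0,r_1,r_2}(f_0,f_1,f_2)$. We first show that for arbitrary truncations
\begin{equation}\label{eq:global}
\int_0^\infty\!\!\int_\R\A(\f;\theta,t)\,d\theta\,\frac{dt}t\lesssim\|\M\|_{L^1}.
\end{equation}
We claim that each dyadic interval $I$ has an open set $O$ with $|O|\le|I|/2$ such that the integral over $\{\theta\in I,\ t\le|I|,\ \dist(\theta,O^c)\le2t\}$ is $\lesssim|I|\inf_I\M$. By scaling and translation let $I=[0,1)$, and split each $f_j$ into its parts on and off $3I$.

Suppose first that all three functions live on $3I$, and normalize $\langle f_j\rangle_{3I,r_j}=1$. Write $f_j=\sum_{n\ge0}2^nf_{j,n}$, where $|f_{j,n}|\le1$ and $|\{f_{j,n}\ne0\}|\lesssim2^{-nr_j}$. For $\n=(n_0,n_1,n_2)$ put $\delta_j=2^{-n_jr_j}$ and $|\n|=\sum n_j$. If $\varepsilon$ is small, the numbers $(1/r_j+2\varepsilon)/(1-\varepsilon)$ are at most $1$ and have sum at most $2$. Hence
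\[
\Delta^{1-\varepsilon}\le\prod_j\delta_j^{1/r_j+2\varepsilon}\le2^{-(1+2\varepsilon)|\n|}.
\]
Apply Theorem~\ref{thm:local} with $\eta=c2^{-\varepsilon|\n|}$, let $O$ be the union of the resulting sets, and sum over $\n$.

If one of the functions vanishes on $3I$, use the trivial bound
\[
\A(\f;\theta,t)\lesssim t^{-2}\iint|f_0(y)f_1(y-z)f_2(y+z)|\,e^{-c(|y-\theta|^2+z^2)/t^2}\,dy\,dz .
\]
For $\theta\in I$ we have $|y-\theta|+|z|\ge1$ where the integrand is nonzero. By Young's inequality, the integral over $I\times(0,1]$ is at most a constant times
\[
\sum_{l\ge2}e^{-c'4^l}4^l\prod_j\langle f_j\rangle_{[-2^l,2^l],r_j}\lesssim\inf_I\M .
\]
This proves the claim.

Let $I'$ run over the maximal dyadic intervals in $I\cap O$. A point of $I\times(0,|I|]$ lying in no $I'\times(0,|I'|]$ satisfies $\dist(\theta,O^c)\le2t$. Start with the dyadic intervals of the largest scale that occurs, and repeat the claim in each $I'$. Finitely many generations cover all scales that occur. The sets $I\setminus\bigcup I'$ are disjoint and have measure at least $|I|/2$, so \eqref{eq:global} follows.

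Now let $|\zeta|\le1$ be supported in $[-\frac14,\frac14]$, and put $\Theta=\gamma'*\gamma'*\gamma'*\zeta$. Substituting $x=q+nt\e+x'$ gives, for $F_j=f_j\circ L_j$,
\[
\iint\lambda(F,1;q+nt\e,t)\zeta(n)\,dn\,d\theta(q)=\iint f_0(y)f_1(y-z)f_2(y+z)\Theta_t(z)\,dz\,dy .
\]
A truncation of $f_0$ linearizes a supremum over finitely many ranges of scales. So \eqref{eq:global} and monotone convergence yield
\begin{equation}\label{eq:smooth}
\int\sup_{a,b\in2^\Z}\Big|\int f_1(y-z)f_2(y+z)\int_a^b\Theta_t(z)\frac{dt}t\,dz\Big|\,|f_0(y)|\,dy\lesssim\|\M\|_{L^1}.
\end{equation}
By dilation, $2^\Z$ may be replaced by $\beta2^\Z$, uniformly in $\beta>0$.

Let $\omega(y)=(\frac14-|y|)_+$ and $G=(\gamma*\gamma*\gamma)''*\omega$. This is an even Schwartz function with $\widehat G\le0$. Thus $G(0)<0$ and $G(y)-G(0)\simeq\min\{1,y^2\}$.

For $\zeta=\omega'$ the kernel in \eqref{eq:smooth} is $(G'(z/a)-G'(z/b))/z$. It tends uniformly to $G'(z/a)/z$ as $b\to\infty$. Moreover
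\[
\int_1^\infty\frac{G'(z/\beta a)}z\,\frac{d\beta}{\beta^2}=a\,\frac{G(z/a)-G(0)}{z^2}\simeq\frac1a\Big(1+\frac{|z|}a\Big)^{-2}=:P_a(z).
\]
Applying this to $|f_1|,|f_2|$, we get the required bound for $\sup_{a>0}\int|f_1(y-z)f_2(y+z)|P_a(z)\,dz$, and hence for $BM$.

For $\zeta=\omega$ the kernel is
\[
\frac{G(z/a)-G(z/b)}z=-G(0)\frac{\1_{\{a<|z|<b\}}}z+O\big(P_a(z)+P_b(z)\big).
\]
Rounding $a$ and $b$ to powers of $2$ causes an error of the same type. This gives the bound for $BH^*$.
\end{proof}

\subsection{An energy inequality}
Given $u$ and $(q,t)$, let $d\mu_i=u_i(y)\varpi_t(y-q_i)\,dy$. For $\{i,j,l\}=\{0,1,2\}$, let $\|F_j\|_a$ denote the norm in $L^a(\mu_i\times\mu_l)$. Define the grid norm by
\[
[F_j]_m^2=\max\Big\|\int|F_j(x_i,x_l)F_j(x_i',x_l)|\,d\mu_l(x_l)\Big\|_{L^m(\mu_i\times\mu_i)},
\]
where the maximum is over the two orderings of $i,l$. For two kernel triples put
\[
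\B_m(F,F';q,t)=\max_i[F_i]_m\sum_j[F_j]_m\|F'_j\|_{m'}.
\]
A \emph{cutoff} is a compactly supported Lipschitz function $\chi:\Pi\times[t_{k_1+1},t_{k_0}]\to[0,1]$.

\begin{theorem}\label{thm:energy}
Let $m$ be a positive even integer or $\infty$. Let $F^{k_0},\dots,F^{k_1}$ be kernel triples, let $F^{k_1+1}=0$, and let $\chi$ be a cutoff. With an absolute constant,
\begin{align*}
\iint\chi\,\A(F,u)\,dq\,\frac{dt}t\lesssim{}&\iint|\nabla\chi|\,\B_m(F,F)\,dq\,dt\\
&+\sum_{k=k_0}^{k_1}\int_\Pi\chi(q,t_{k+1})\,\B_m(F^k,F^k-F^{k+1};q,t_{k+1})\,dq .
\end{align*}
\end{theorem}

The proof is postponed to Section~\ref{sec:energy}. Fix a Lipschitz function $\xi_0$ on $\Pi$ with $\1_{B(0,2)}\le\xi_0\le\1_{B(0,3)}$. A first consequence is that sets of small density are negligible.

\begin{lemma}\label{lem:small}
Let $\tau\in(0,1)$. Let $\mathbf g=(g_j^k)$ vanish for large $k$ and satisfy $|g_j^k|\le1$ and $\sum_{k\ge0}\|g_j^k-g_j^{k+1}\|_{L^1}\lesssim1$. Suppose that, for one index $j$ and all $k$, the set $\{g_j^k\ne0\}$ has density at most $2\tau$ in every dyadic interval of length $t_k$. Then $\int_0^1\int_0^1\A(\mathbf g;\theta,t)\,d\theta\,dt/t\lesssim\tau^{1/4}$.
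\end{lemma}

\begin{proof}
Let $F_j^k=\tau^{-1/6}g_j^k\circ L_j$, and $F_i^k=\tau^{1/12}g_i^k\circ L_i$ for $i\ne j$. These factors do not change $\A$. With $u\equiv1$ we have $[F_j]_\infty\lesssim\tau^{1/3}$ and $[F_i]_\infty\lesssim\tau^{1/12}$. Hence $\B_\infty(F,F)\lesssim\tau^{1/4}$, and by \eqref{eq:push}
\[
\B_\infty(F^k,F^k-F^{k+1};q,t_{k+1})\lesssim\tau^{1/4}\sum_i\big(\varpi_{t_{k+1}}*|g_i^k-g_i^{k+1}|\big)(\theta(q)).
\]
Apply Theorem~\ref{thm:energy} with $k_0=0$ and $\chi=\xi_0$.
\end{proof}

\subsection{Two stopping time constructions}
Call a truncation \emph{$N$-coarse} if there is a family $\mathcal S$ of dyadic intervals with two properties. First, $\sum_{I\in\mathcal S,\,I\subset I'}|I|\le N|I'|$ for every interval $I'$. Second, for each $k$, $f^k-f^{k+1}$ vanishes outside the members of $\mathcal S$ of length $t_k$ or $t_{k+1}$.

\begin{lemma}\label{lem:coarse}
Let $\tau\in(0,1)$. For every truncation $(f^k)$ there is a $(2/\tau)$-coarse truncation $(\tilde f^k)$, with $\tilde J(y)\subset J(y)$, such that $\{f^k\ne\tilde f^k\}$ has density at most $2\tau$ in every dyadic interval of length $t_k$.
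\end{lemma}

\begin{proof}
Ignore the points with $J(y)=\varnothing$. Let $k$ increase through the finite range of scales. At step $k$, call $y$ pending if $\min J(y)\le k$ and $y$ has not yet been admitted. Whenever the pending points have density greater than $\tau$ in a dyadic interval $I$ of length $t_k$, select $I$ and admit those points. The points still pending then have density at most $\tau$ in all intervals of that generation. Each point is admitted at most once, so the selected intervals satisfy the packing condition with constant $1/\tau$.

Run a second process with $k$ decreasing and with the condition $\max J(y)\ge k$. Let $\tilde J(y)$ be the set of $k$ such that $y$ has been admitted, in each process, by the end of step $k$. This is an interval contained in $J(y)$. If $k\in J(y)\setminus\tilde J(y)$, then $y$ is still pending after step $k$ of one process. Let $\mathcal S$ consist of all selected intervals.
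\end{proof}

Fix $j$. A set $G\subset\R$ is \emph{$(d,\kappa)$-regular at scale $\ell$} if
\[
\iint_{V\times U}\1_G(L_jx)\,dx_i\,dx_l\le d|V||U|+\kappa\ell^2
\]
for all measurable $V,U$ of diameter at most $\ell$. Tile $\R$ by intervals of length $\ell$ and use the layer cake formula on each. For $t\ge\ell/2$ and $0\le\varphi,\psi\le1$ this gives
\begin{multline}\label{eq:reg}
\iint\1_G(L_jx)\varphi(x_i)\psi(x_l)\varpi_t(x_i-q_i)\varpi_t(x_l-q_l)\,dx_i\,dx_l\\
\le d\int\varphi\,\varpi_t(\cdot-q_i)\int\psi\,\varpi_t(\cdot-q_l)+C\kappa .
\end{multline}

For $j\in\{1,2\}$ let $\bar\jmath=3-j$, so that $L_j$ involves $x_0$ and $x_{\bar\jmath}$. A \emph{$\kappa$-piece} $P$ of scale $\ell_P$ consists of sets $C_P,V_P,U_P\subset\R$ and a number $c_P>0$. We require that $V_P$ and $U_P$ have diameter at most $\ell_P$ and measure at least $\kappa\ell_P$, and that the function $\nu_P$ defined by
\[
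\nu_P(L_jx)=c_P\int_\R\1_{V_P}(x_0-\sigma v_0)\1_{U_P}(x_{\bar\jmath}-\sigma v_{\bar\jmath})\,d\sigma
\]
is at least $1$ on $C_P$. Note that $\int\nu_P\simeq c_P|V_P||U_P|$.

\begin{lemma}\label{lem:capture}
Let $|E|<\infty$, $d>0$ and $0<\kappa\le\frac12$. There are sets $E=G^{-1}\supset G^0\supset G^1\supset\cdots$ such that, for $k\ge0$, $G^k$ is $(d,\kappa)$-regular at scale $t_k$, and $G^{k-1}\setminus G^k$ is a finite disjoint union of sets $C_P$. Each such $P$ is a $\kappa$-piece of scale $t_k$ with $\int\nu_P\lesssim d^{-1}|C_P|\log(1/\kappa)$.
\end{lemma}

\begin{proof}
Suppose that $V,U$ show that $G$ is not regular at scale $\ell$. Then $|V|,|U|\ge\kappa\ell$. Let $h$ be the function $\nu_P$ formed from $V,U$ with $c_P=1$. It satisfies $h\lesssim\ell$ and lives on an interval of length $\lesssim\ell$. For a Jacobian constant $c$,
\[
c\int_Gh>cd\int h+\kappa\ell^2 .
\]
The set $\{h\le c'\kappa\ell\}$ contributes at most $\kappa\ell^2/2$ to the left side. Dyadic pigeonholing gives $\beta\lesssim\ell$ such that $C_P=G\cap\{h\ge\beta\}$ satisfies
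\[
\beta|C_P|\log(1/\kappa)\gtrsim d\int h+\kappa\ell^2 .
\]
Put $c_P=1/\beta$ and remove $C_P$ from $G$. Since $|C_P|\gtrsim\kappa\ell/\log(1/\kappa)$, finitely many removals make the set regular. Do this for $\ell=t_0,t_1,\dots$ in turn.
\end{proof}

\subsection{An estimate for regular functions}
For a cutoff $\chi$ let $\sh\chi=\bigcup_{(q,t)\in\supp\chi}B(q,t)$.

\begin{lemma}\label{lem:tree}
Let $m$ be even, $\vartheta\in(0,1)$, $0\le u_i\le1$, and $a_i,d_i\gtrsim\vartheta$. Let $\f$ be a triple of $(2/\vartheta)$-coarse truncations of functions bounded by $1$, vanishing for $k>k_1$. Suppose that $f_j^k$ vanishes off a set $G_j^k$ which decreases in $k$ and is $(d_j,\vartheta^{4m})$-regular at scale $t_k$. If $\int u_i\varpi_t(\cdot-q_i)\lesssim a_i$ on $\supp\chi$, then
\[
\iint\chi\,\A(\f,u)\,dq\,\frac{dt}t\lesssim_m\vartheta^{-6/m}\Big(|\sh\chi|+\iint|\nabla\chi|\,dq\,dt\Big)\prod_ia_id_i .
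\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:energy} to $F_j^k=d_j^{-1}f_j^k\circ L_j$ and the densities $u_i/a_i$. The quantity $[F_j]_m^{2m}$ is an integral of a product over the edges of the complete bipartite graph $K_{2,m}$. Remove its $2m$ edges one at a time by \eqref{eq:reg}, with the variables off the current edge held fixed. On $\supp\chi$ this gives
\[
[F_j]_m^{2m}\lesssim_m1+\vartheta^{4m}\vartheta^{-(3m+2)}\lesssim1 .
\]
Similarly $\|F_j\|_1\lesssim1$, while $|F_j|\lesssim\vartheta^{-1}$. Thus $\B_m(F,F)\lesssim_m\vartheta^{-1/m}$, which handles the first term of Theorem~\ref{thm:energy}.

For the second term fix $j$, and let $z_k(q)=\|F_j^k-F_j^{k+1}\|_1$, computed at $(q,t_{k+1})$. Since $\|F_j^k-F_j^{k+1}\|_{m'}\lesssim\vartheta^{-1/m}z_k^{1-1/m}$, it suffices to prove
\begin{equation}\label{eq:zk}
\sum_k\int\chi(q,t_{k+1})z_k(q)^{1-1/m}\,dq\lesssim\vartheta^{-5/m}|\sh\chi| .
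\end{equation}
Choose discs greedily by decreasing radius. We obtain disjoint $B(o,R)$, with $(o,R)\in\supp\chi$, such that every $(q,t)\in\supp\chi$ has $q\in B(o,2R)$ and $t\le R$ for one of them. Fix one such disc, and let $k_*$ be the least $k\ge k_0$ with $t_{k+1}\le R$.

We have $\sum_{k\ge k_*}|f_j^k-f_j^{k+1}|\le2\cdot\1_{G_j^{k_*}}$. For $t\le R$ we also have
\[
\int_{B(o,2R)}\varpi_t(x_i-q_i)\varpi_t(x_l-q_l)\,dq\lesssim R^2\varpi_R(x_i-o_i)\varpi_R(x_l-o_l).
\]
Hence \eqref{eq:reg}, used at $(o,R)$, gives $\sum_{k\ge k_*}\int_{B(o,2R)}z_k\lesssim R^2$.

On the other hand, \eqref{eq:push} and coarseness give
\[
z_k(q)\lesssim\vartheta^{-3}\sum_{I\in\mathcal S,\ |I|\in\{t_k,t_{k+1}\}}\Big(1+\frac{\dist(\theta(q),I)}{|I|}\Big)^{-10}.
\]
By the packing condition,
\[
\sum_{k\ge k_*}\int_{B(o,2R)}z_k^{1/2}\lesssim\vartheta^{-3/2}\sum_{I\in\mathcal S,\ |I|\le2R}R|I|\Big(1+\frac{\dist(\theta(o),I)}R\Big)^{-4}\lesssim\vartheta^{-5/2}R^2 .
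\]
Since $1-\frac1m=(1-\frac2m)+\frac2m\cdot\frac12$, H\"older's inequality bounds the contribution of the disc by $\vartheta^{-5/m}R^2$. Summing over the discs proves \eqref{eq:zk}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
We use only the properties of the $L_j$ listed before \eqref{eq:push}, which are symmetric in $j$. So we may assume $\Delta=\delta_1\delta_2$. We may also assume $f_j^k=0$ for $k<0$. Let $K=2/\Delta$ and fix a large integer $H$. Constants may depend on $H$. We write $a\lessapprox b$ for $a\lesssim K^{C/H}b$ with $C$ absolute. It suffices to bound the integral by $\lessapprox\eta^{-1}\Delta$.

\smallskip\noindent{\bf Step 1: decomposition into types.}
Let $\kappa_1=K^{-4}$. Given $\kappa_i$, let $m_i$ be the least positive even integer with $\kappa_i^{-24/m_i}\le K^{1/H}$, and put $\kappa_{i+1}=\kappa_i^{16m_i}$. For $i\le2H$ the numbers $m_i$ and $\log(1/\kappa_i)/\log K$ are bounded in terms of $H$.

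Fix $j\in\{1,2\}$. For $1\le i\le2H$ and $0<\alpha<H$, apply Lemma~\ref{lem:capture} to $E_j$ with $d=\delta_jK^{\alpha/H}$ and $\kappa=\kappa_i$. Call the resulting sets $G^k_{i,\alpha}$. For $\alpha=H$ we have $d\ge1$, and we put $G^k_{i,H}=E_j$. For $\alpha=0$ put $G^k_{i,0}=\varnothing$ for $k\ge0$, and cover $E_j$ by $O(1)$ pieces of scale $1$ with $V_P,U_P$ unit intervals and $c_P\simeq1$. In every case the pieces of the process $(i,\alpha)$ satisfy $\sum_P\int\nu_P\lesssim K^{-\alpha/H}\log K$.

For $y\in E_j$, let $\alpha_i(y,k)$ be the largest $\alpha$ such that $y\notin G^k_{i',\alpha}$ for some $i'\le i$. It lies in $\{0,\dots,H-1\}$ and is nondecreasing in both $i$ and $k$. Call $(\alpha_i(y,k))_{i\le2H}$ the \emph{type} of $(y,k)$. For fixed $y$, each type occurs on an interval of values of $k$. Splitting by type therefore writes $(f_j^k)$ as a sum of boundedly many truncations. It suffices to treat one type for $f_1$ and one for $f_2$, with an exceptional set of measure at most $c_H\eta$.

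The sum of the two types is a nondecreasing sequence of $2H$ integers in $[0,2H-2]$. So there is $i<2H$ such that $\alpha_i=\alpha_{i+1}$ in both types. Put $\kappa=\kappa_i$, $m=m_i$ and $\vartheta=\kappa^4$. For $j=1,2$ let $d_j=\delta_jK^{(\alpha_i+1)/H}$, with $\alpha_i$ taken from the type of $f_j$. Then:
\begin{itemize}
\item $f_j^k$ vanishes off $G^k_{i+1,\alpha_i+1}$, which is $(d_j,\vartheta^{4m})$-regular at scale $t_k$;
\item if $f_j^k(y)\ne0$, then $y$ lies in a piece of scale at least $t_k$ from one of the processes $(i',\alpha_i)$, $i'\le i$.
\end{itemize}
Let $\mathcal P_j$ be the family of pieces of these processes, down to the finest scale that occurs. All of them are $\kappa$-pieces. Assign each $y$ to a piece of largest scale containing it, and shrink the sets $C_P$ accordingly. They are now disjoint, $f_j^k\1_{C_P}=0$ unless $t_k\le\ell_P$, and
\begin{equation}\label{eq:budget}
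\sum_{P\in\mathcal P_j}c_P|V_P||U_P|\lessapprox\delta_j/d_j .
\end{equation}

Finally, replace all three truncations by those of Lemma~\ref{lem:coarse} with $\tau=K^{-4}$. By trilinearity and Lemma~\ref{lem:small}, the error is $O(K^{-1})$. The properties above persist, and the truncations are now $(2/\vartheta)$-coarse.

\smallskip\noindent{\bf Step 2: rectangles and the exceptional set.}
For $\pi=(P,\sigma)\in\mathcal P_j\times\R$ let $V_\pi=V_P+\sigma v_0$ and $U_\pi=U_P+\sigma v_{\bar\jmath}$. Write $\int d\pi=\sum_Pc_P\int d\sigma$. With $\varphi_P^k=f_j^k\1_{C_P}/\nu_P$ we have $|\varphi_P^k|\le|f_j^k|$ and
\begin{equation}\label{eq:expand}
f_j^k(L_jx)=\int\varphi_P^k(L_jx)\1_{V_\pi}(x_0)\1_{U_\pi}(x_{\bar\jmath})\,d\pi .
\end{equation}
Choose $o_P\in\Pi$ with its coordinates $0$ and $\bar\jmath$ in $V_P$ and $U_P$, and let $o_\pi=o_P+\sigma v$. Define on $\Pi$
\[
\Phi_\pi(q)=\1_{B(o_\pi,200\ell_P)}(q)\,\big(\1_{V_\pi}(q_0)+\kappa\big)\,M\1_{U_\pi}(q_{\bar\jmath}).
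\]
The last factor is $\gtrsim\kappa$ on this disc, and $\int_\Pi\Phi_\pi\lesssim|V_P||U_P|\log(1/\kappa)$. The function $\int\Phi_\pi(q)\,d\pi$ is invariant along $v$, so it equals $\Psi_j(\theta(q))$ for some $\Psi_j$. By \eqref{eq:budget},
\begin{equation}\label{eq:Psi}
\|\Psi_j\|_{L^1(\R)}\lessapprox\delta_j/d_j .
\end{equation}
With $c_0$ a small absolute constant and then $C$ large, put
\begin{gather*}
Z=\{\Psi_2\le C\eta^{-1}\|\Psi_2\|_{L^1}\},\\
O=\{M\1_{Z^c}>c_0\}\cup\bigcup_{j=1,2}\{M\1_{E_j}>C\eta^{-1}\delta_j\}.
\end{gather*}
Then $|O|\le c_H\eta$. Fix a nondecreasing Lipschitz function $\phi$ equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Let
\[
\chi_0(q,t)=\xi_0(q)\big(1-\phi(\dist(\theta(q),O^c)/t)\big).
\]
It remains to estimate $\iint\chi_0\A(\f,1)\,dq\,dt/t$.

Let $\pi=(P,\sigma)$ refer to $j=1$ and $\pi'=(P',\sigma')$ to $j=2$. By \eqref{eq:expand},
\[
\A(\f,1)\le\iint\A_{\pi\pi'}\,d\pi\,d\pi',\qquad\A_{\pi\pi'}:=\A\big((f_0,\varphi_P,\varphi_{P'}),u\big),
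\]
where $u=(\1_{V_\pi\cap V_{\pi'}},\1_{U_{\pi'}},\1_{U_\pi})$. Choose $\xi_\pi$ with $\1_{B(o_\pi,10\ell_P)}\le\xi_\pi\le\1_{B(o_\pi,20\ell_P)}$ and $|\nabla\xi_\pi|\lesssim1/\ell_P$. We split according to
\[
1\le(1-\xi_\pi)+(1-\xi_{\pi'})+\xi_\pi\xi_{\pi'} .
\]

If $\xi_\pi(q)\ne1$, then $|x-q|\ge3\ell_P$ whenever $x_0\in V_\pi$ and $x_2\in U_\pi$. Put absolute values inside $\lambda$, use the Gaussian decay, and integrate in $\pi,\pi'$. Since $L_1$ and $L_2$ are independent,
\[
\iint(1-\xi_\pi)\A_{\pi\pi'}\,d\pi\,d\pi'\lesssim\sum_{P:\,\ell_P\ge t}\frac t{\ell_P}(\varpi_t*\1_{C_P})(\theta(q))\,(\varpi_t*\1_{E_2})(\theta(q)).
\]
On $\supp\chi_0$ the last factor is $\lesssim\delta_2/\eta$. This term therefore contributes $\lesssim\eta^{-1}\delta_2\sum_P|C_P|\lesssim\eta^{-1}\Delta$. The term with $1-\xi_{\pi'}$ is symmetric.

\smallskip\noindent{\bf Step 3: one pair of rectangles.}
Fix $\pi,\pi'$ and let $\ell=\min\{\ell_P,\ell_{P'}\}$, so that $\A_{\pi\pi'}=0$ for $t>\ell$. Let $\chi=\chi_0\xi_\pi\xi_{\pi'}$, regarded as a cutoff with $t_{k_0}=\ell$, and assume $\chi\not\equiv0$. Put $\Phi=\Phi_\pi\Phi_{\pi'}\cdot(\1_Z\circ\theta)$. We claim that
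\begin{equation}\label{eq:pair}
\iint\chi\,\A_{\pi\pi'}\,dq\,\frac{dt}t\lessapprox d_1d_2\|\Phi\|_{L^1(\Pi)}.
\end{equation}

Let $(q,t)\in\supp\chi$ and $t\le R\le50\ell$. The disc $B(q,3R)$ lies in both discs that define $\Phi$. It contains the points $q+a(1,0,-1)+b(0,1,-1)$ with $|a|,|b|\le R$, on which $\theta$ is a nonconstant affine function of $b$. Since $\dist(\theta(q),O^c)\le3R$ and $c_0$ is small, for each $a$ at least half of the values of $b$ give $\theta\in Z$. Thus
\begin{equation}\label{eq:lower}
\int_{B(q,3R)}\Phi\gtrsim R\int_{|y-q_0|\le R}(u_0(y)+\kappa^2)\,dy\ \prod_{i=1,2}\ \inf_{|y-q_i|\le3R}Mu_i(y).
\end{equation}

Let $g_0$ be the uncentered maximal function of $\Phi$ over discs in $\Pi$, and let $g_i(q)=Mu_i(q_i)$ for $i=1,2$. Put
\[
\Omega_i^n=\{g_i>2^n\},\qquad T_i^n(q,t)=\phi\big(\dist(q,\Pi\setminus\Omega_i^n)/t\big).
\]
We have $T_i^n=0$ for $n\ge2$. By \eqref{eq:lower} with $R=\ell$, there is $n_*$ with $2^{n_*}\simeq\kappa^4$ such that every $T_i^{n_*}$ equals $1$ on $\supp\chi$. So $\chi$ is the sum of the $O(\log^3K)$ cutoffs
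\[
\chi_\n=\chi\prod_{i=0}^2\big(T_i^{n_i}-T_i^{n_i+1}\big),\qquad n_*\le n_i\le1 .
\]
For $(q,t)\in\supp\chi_\n$,
\begin{equation}\label{eq:tent}
B(q,2t)\subset\Omega_i^{n_i},\qquad\dist(q,\Pi\setminus\Omega_i^{n_i+1})\le3t .
\end{equation}
For fixed $q$, the gradient of each factor of $\chi_\n$ has integral $O(1)$ in $t$. Hence, by the weak type $(1,1)$ inequality,
\[
|\sh\chi_\n|+\iint|\nabla\chi_\n|\lesssim|\Omega_0^{n_0}|\lesssim2^{-n_0}\|\Phi\|_{L^1(\Pi)}.
\]

Next we bound the masses on $\supp\chi_\n$. For $i=1,2$, \eqref{eq:tent} gives $\int u_i\varpi_t(\cdot-q_i)\lesssim a_i:=2^{n_i}$. It also gives $Mu_i>a_i$ on $[q_i-t,q_i+t]$. The standard inequality $|I\cap\{Mu>a\}|\lesssim a^{-1}|I|\inf_IMu$ then shows that the infima in \eqref{eq:lower} are $\gtrsim a_it/R$. The left side of \eqref{eq:lower} is $\lesssim2^{n_0}R^2$ by \eqref{eq:tent}. Therefore
\[
\int_{|y-q_0|\le R}u_0\,dy\lesssim a_0R^3t^{-2},\qquad a_0:=2^{n_0-n_1-n_2}.
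\]
Since $u_0$ vanishes for $|y-q_0|>21\ell$, summing over dyadic $R$ gives $\int u_0\varpi_t(\cdot-q_0)\lesssim a_0$.

All $a_i$ and $d_j$ are $\gtrsim\vartheta$, and $\vartheta^{-6/m}\le K^{1/H}$. Apply Lemma~\ref{lem:tree} to $\chi_\n$, with $d_0=1$ and $G_0^k=\R$. Since $a_0a_1a_2=2^{n_0}$, summing over $\n$ proves \eqref{eq:pair}.

\smallskip\noindent{\bf Step 4: summation.}
If $\chi\not\equiv0$, then $\Phi$ is supported in a fixed disc about the origin. Integrating \eqref{eq:pair} over these $\pi,\pi'$ and using \eqref{eq:Psi}, we get the bound
\[
\lessapprox d_1d_2\int_Z\Psi_1\Psi_2\lesssim\eta^{-1}d_1d_2\|\Psi_1\|_{L^1}\|\Psi_2\|_{L^1}\lessapprox\eta^{-1}\Delta .
\]
Choosing $H$ large in terms of $\varepsilon$ completes the proof. \qed

\section{The energy inequality}\label{sec:energy}

This section proves Theorem~\ref{thm:energy}.

\subsection{Matrix inequalities}
All matrices are real. Let $S\ge0$ have eigenvalues $s_a$. Let $Y$ and $D$ be symmetric, with the range of $Y$ inside that of $S$. In an eigenbasis of $S$, summing over positive eigenvalues, put
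\[
\h_S(Y)=\sum_{a,b}\frac{Y_{ab}^2}{\sqrt{s_a}+\sqrt{s_b}},\qquad\q_S(D)=\sum_{a,b}\frac{s_as_bD_{ab}^2}{\sqrt{s_a}+\sqrt{s_b}}.
\]
The form $\h_S$ is the Hessian of $\frac23\tr S^{3/2}$ on the range of $S$. We write $\h_S(Y,Y')$ for its polarization.

\begin{lemma}\label{lem:matrix}
The form $\h_S$ decreases and $\q_S$ increases with $S$. Moreover, for rectangular $R$ and symmetric $T$,
\begin{gather}
\h_{R^{\mathsf T}R}(R^{\mathsf T}DR)=\q_{RR^{\mathsf T}}(D),\label{eq:m1}\\
\h_{S+S'}(Y+Y')\le\sqrt2\,\big(\h_S(Y)+\h_{S'}(Y')\big),\label{eq:m2}\\
|\tr(DT)^3|\le6\|D\|\,\q_{T^2}(D).\label{eq:m3}
\end{gather}
\end{lemma}

\begin{proof}
In an eigenbasis one checks that
\begin{align*}
\h_S(Y)&=\sup_{W=W^{\mathsf T}}\big(2\tr YW-2\tr S^{1/2}W^2\big),\\
\q_S(D)&=\frac1\pi\int_0^\infty\tr\big(S(S+z)^{-1}D\big)^2\sqrt z\,dz .
\end{align*}
The monotonicity follows because $S^{1/2}$ and $S(S+z)^{-1}$ are operator monotone. Operator concavity gives $(S+S')^{1/2}\ge(S^{1/2}+S'^{1/2})/\sqrt2$, and hence \eqref{eq:m2}. The singular value decomposition gives \eqref{eq:m1}.

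For \eqref{eq:m3}, diagonalize $T$ with $|\tau_1|\le|\tau_2|\le\cdots$. Then
\[
\tr(DT)^3=\sum_{a,b,c}\tau_a\tau_b\tau_cD_{ab}D_{bc}D_{ca}.
\]
Split the sum by the first position at which the largest index occurs. By cyclicity each of the three parts has the form $\sum_a\tau_a\langle D\xi_a,\xi_a'\rangle$. Here $\xi_a$ and $\xi'_a$ are restrictions of $(\tau_bD_{ab})_b$ to $b\le a$ or to $b<a$. Each part is therefore at most
\[
\|D\|\sum_{b\le a}|\tau_a|\tau_b^2D_{ab}^2\le2\|D\|\,\q_{T^2}(D).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:energy}}
The case $m=\infty$ follows by letting $m\to\infty$, so let $m$ be finite. Both sides are continuous under bounded almost everywhere convergence of the kernels. We may therefore assume that all kernels are constant on products of finitely many disjoint intervals, called cells, and vanish elsewhere. On the $i$th axis discard the cells where $u_i$ has integral zero. The kernel $F_j$ becomes a matrix $F_{il}=F_{li}^{\mathsf T}$, where $\{i,j,l\}=\{0,1,2\}$.

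Let $(\sigma_0,\sigma_1,\sigma_2)$ be a permutation of $(1,\frac{11}{10},\frac{11}{10})$. Let $N_i$ be the positive diagonal matrix with entries $\int_{\rm cell}u_i(y)\gamma_{\sqrt{\sigma_i}\,t}(y-p_i)\,dy$. With $\partial_i=\partial/\partial p_i$ it satisfies $t^{-1}\partial_tN_i=\sigma_i\partial_i^2N_i$. Define
\begin{gather*}
D_i=N_i^{-1}\partial_iN_i,\qquad W_{il}=N_i^{1/2}F_{il}N_l^{1/2},\qquad R_j=[\,W_{ji}\ \ W_{jl}\,],\\
S_j=R_jR_j^{\mathsf T},\qquad e_j=\tfrac23\tr S_j^{3/2},\qquad e=e_0+e_1+e_2,\qquad A_j=\q_{S_j}(D_j).
\end{gather*}
The rank of $S_j$ is constant, so $e_j$ is smooth in the entries of the $N_i$.

\smallskip\noindent{\bf Step 1: monotonicity.}
Let $H_{j,a}$ be the Hessian of $e_j$, as a function of $N_a$, in the direction $\partial_aN_a$. The heat equation gives
\begin{equation}\label{eq:heat}
t^{-1}\partial_te_j=\sum_a\sigma_a\big(\partial_a^2e_j-H_{j,a}\big).
\end{equation}
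The matrix $R_j^{\mathsf T}R_j$ is linear in $N_j$, so $H_{j,j}=A_j$ by \eqref{eq:m1}. The matrix $S_j$ is linear in $(N_i,N_l)$. With $Y_i=W_{ji}D_iW_{ji}^{\mathsf T}$ we get
\[
H_{j,i}=\h_{S_j}(Y_i),\qquad X_j:=\partial_i\partial_le_j=\h_{S_j}(Y_i,Y_l).
\]
In particular $H_{j,i}+H_{j,l}\ge2|X_j|$. By Lemma~\ref{lem:matrix} and $W_{ij}W_{ij}^{\mathsf T}\le S_i$,
\[
4X_j\le\h_{S_j}(Y_i+Y_l)\le\sqrt2\,\big(\q_{W_{ij}W_{ij}^{\mathsf T}}(D_i)+\q_{W_{lj}W_{lj}^{\mathsf T}}(D_l)\big)\le\sqrt2\,(A_i+A_l).
\]
Hence $\sum_jX_j^+\le2^{-1/2}\sum_jA_j$.

Fix a smooth even $\psi$, nonincreasing on $[0,\infty)$, with $\1_{[-1/4,1/4]}\le\psi\le\1_{[-1/3,1/3]}$. Let $\Xi(y)=\int_{|y|}^\infty z\psi(z)\,dz$. Then $0\le\Xi\le\psi/18$ and $t^{-1}\partial_t\psi_t=(\Xi_t)''$. For a fixed triple $F$ set
\[
\mathcal E(F,t)=\int_\R\int_\Pi\chi(q,t)\psi_t(n)\,e(q+n\e,t)\,dq\,dn .
\]
Differentiate in $t$, use \eqref{eq:heat}, and move both derivatives from $\Xi_t$ onto $e$. Note that $\partial_n=\frac13\sum_a\partial_a$ and
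\[
\partial_a\partial_b-\partial_i\partial_l=(\partial_a-\partial_i)\partial_b+(\partial_b-\partial_l)\partial_i .
\]
The differences in parentheses are tangent to $\Pi$. After an integration by parts in $q$, every second derivative of $e_j$ may thus be replaced by $X_j$, with an error controlled by $|\nabla\chi||\nabla_pe_j|$. The remaining integrand is at most
\[
t\chi\psi_t\sum_j\Big[\Big(\frac{16}5+\frac1{18}-2\Big)X_j^+-A_j\Big]\le-\frac1{10}\,t\chi\psi_t\sum_jA_j .
\]
Consequently
\begin{equation}\label{eq:mono}
\frac t{10}\iint\chi\psi_t\sum_jA_j\le-\partial_t\mathcal E(F,t)+C\iint|\nabla\chi|\,\psi_t\sum_j\big(e_j+t|\nabla_pe_j|\big).
\end{equation}

\smallskip\noindent{\bf Step 2: the form.}
Let $A_j^*$ be the value of $A_j$ for the permutation with $\sigma_j=1$. We claim that
\begin{equation}\label{eq:form}
|\lambda(F,u;p,t)|\lesssim t^2\sum_jA_j^* .
\end{equation}
In this step $N_i$ is formed with $\sigma_i=1$, and a tilde marks objects formed with all $\sigma_i=\frac{11}{10}$. Then $N_i\lesssim\tilde N_i$, and $D_i^*=\tilde N_i^{-1}\partial_iN_i$ has norm $\lesssim1/t$.

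Let $T$ be the symmetric block matrix with off-diagonal blocks $\tilde W_{il}$ and zero diagonal blocks. Let $D^*$ be block diagonal with blocks $D_i^*$. Then $|\lambda|=\frac16t^3|\tr(D^*T)^3|$. The diagonal blocks of $T^2$ are the $\tilde S_j$, so $T^2\le3\bigoplus_j\tilde S_j$. By Lemma~\ref{lem:matrix},
\[
|\lambda|\lesssim t^2\sum_j\q_{\tilde S_j}(D_j^*).
\]
Write $\tilde R_j=\tilde N_j^{1/2}Q$. The same lemma gives
\[
\q_{\tilde S_j}(D_j^*)=\h_{Q^{\mathsf T}\tilde N_jQ}\big(Q^{\mathsf T}(\partial_jN_j)Q\big)\lesssim\h_{Q^{\mathsf T}N_jQ}\big(Q^{\mathsf T}(\partial_jN_j)Q\big)=A_j^* .
\]
This proves \eqref{eq:form}.

\smallskip\noindent{\bf Step 3: the gradient.}
Fix a permutation again, and let $p=q+n\e$ with $|n|\le t/3$. Regard $N_i$ as a measure on the cells. By Jensen's inequality, $(1+t|D_i|)^2N_i\lesssim\mu_i$ on each cell.

As a function of $R_j$, $e_j$ is convex with gradient $2S_j^{1/2}R_j$. Write the block of $S_j^{1/2}R_j$ corresponding to $W_{ji}$ as $N_j^{1/2}\Gamma N_i^{1/2}$. From a singular value decomposition $R_j=\sum_a\rho_a\alpha_a\beta_a^{\mathsf T}$ form the vectors
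\[
\xi(x)=N_j(x)^{-1/2}(\rho_a\alpha_a(x))_a,\qquad\zeta(y)=N_i(y)^{-1/2}(\rho_a\beta_a(y))_a ,
\]
where $x$ and $y$ are cells of the $j$th and $i$th axes. Then $\Gamma(x,y)=\langle\xi(x),\zeta(y)\rangle$, and
\begin{align*}
\langle\zeta(y),\zeta(y')\rangle&=\sum_xF_{ji}(x,y)F_{ji}(x,y')N_j(x),\\
\langle\xi(x),\xi(x')\rangle&=\sum_{b\ne j}\sum_zF_{jb}(x,z)F_{jb}(x',z)N_b(z).
\end{align*}
Since $m$ is even, the Cauchy--Schwarz inequality for tensor powers gives
\begin{align*}
\|\Gamma\|_{L^m(N_j\times N_i)}^m&=\Big\langle\sum_x\xi(x)^{\otimes m}N_j(x),\ \sum_y\zeta(y)^{\otimes m}N_i(y)\Big\rangle\\
&\le\|\langle\xi,\xi\rangle\|_{L^m(N_j\times N_j)}^{m/2}\|\langle\zeta,\zeta\rangle\|_{L^m(N_i\times N_i)}^{m/2}.
\end{align*}
The matrix $F_{ji}$ represents $F_l$, so $\|\Gamma\|_{L^m(N_j\times N_i)}\lesssim[F_l]_m\max_b[F_b]_m$.

Now $e_j=\frac23\langle S_j^{1/2}R_j,R_j\rangle$. A derivative $\partial_aR_j$ multiplies the rows or columns belonging to the $a$th axis by $D_a/2$. H\"older's inequality and convexity therefore give
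\begin{equation}\label{eq:grad}
\sum_j\big(e_j+t|\nabla_pe_j|\big)\lesssim\B_m(F,F;q,t),\qquad e(F)-e(F')\le C\,\B_m(F,F-F';q,t).
\end{equation}

Finally, integrate \eqref{eq:mono} with $F=F^k$ over $(t_{k+1},t_k]$ and sum in $k$. Since $\mathcal E(F^{k_0},t_{k_0})\ge0$, the terms $-\partial_t\mathcal E$ contribute at most
\[
\sum_k\big(\mathcal E(F^k,t_{k+1})-\mathcal E(F^{k+1},t_{k+1})\big).
\]
Sum over the three choices of $\sigma$. Apply \eqref{eq:form} on the left and \eqref{eq:grad} on the right. \qed

\section{Weights and Banach function spaces}\label{sec:spaces}

For $0<\delta\le\frac1{10}$ let
\[
\beta_0^\delta=\1_{[-\delta,\delta]},\qquad\beta_1^\delta=\1_{[-1-2\delta,-1+2\delta]},\qquad\beta_2^\delta=\1_{[1-2\delta,1+2\delta]}.
\]
Each $T\in\{BH,BH^*,BM\}$ satisfies $T(\beta_1^\delta,\beta_2^\delta)\gtrsim\delta$ on $[-\delta,\delta]$. Indices are taken modulo $3$.

\subsection{Proof of Theorem~\ref{thm:main}}
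\emph{Sufficiency of} (a). If $\tilde r_j>r_j$ for all $j$, then Theorem~\ref{thm:sparse} applies to the $\tilde r_j$. By parts (i) and (iii) of Lemma~\ref{lem:known}, (c) holds for every $\vec p$, uniformly over weights with $[\vec w]\le Q$. Part (ii) then gives (b). Statement (d) follows from part (iv) and $\M_{\tilde r_0,\tilde r_1,\tilde r_2}(f_0,f_1,f_2)\le\prod_jM_{\tilde r_j}f_j$.

\smallskip\emph{Necessity of} (a) \emph{for} (b) \emph{and} (c). By Lemma~\ref{lem:known}(ii), (b) implies (c) for some $\vec p$. Suppose that (a) fails. Then $\sum b_j>1$, and we choose $0<a_j<b_j$ with $\sum a_j>1$. With $(z_0,z_1,z_2)=(0,-1,1)$ put
\[
u_j(x)=\min\{1,|x-z_j|\}^{a_j},\qquad w_j=u_j/u_{j+1}.
\]
Since $\langle u_j^{-1}\rangle_{I,1/b_j}\lesssim1/\sup_Iu_j$, we have $[\vec w]<\infty$. Testing (c) on $\beta_1^\delta,\beta_2^\delta$ gives $\delta^{1-a_0+1/p}\lesssim\delta^{a_1+a_2+1/p}$, which is false for small $\delta$. Together with Lemma~\ref{lem:known}(i), this also proves the last assertion of Theorem~\ref{thm:sparse}.

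\smallskip\emph{Necessity of} (a) \emph{for} (d). Suppose that (a) fails. Choose $0<a_j<1/r_j$ with $a:=\sum a_j>2$, and put $1/p_j=a_j/a$. For $i\ge1$ let $\delta_i=(i+100)^{-1/2}$ and $\omega_j^i=(M\beta_j^{\delta_i})^{a_j}$. Then $\|\omega_j^i\|_{L^{p_j}}\lesssim1$, and $M_{r_j}\omega_j^i\lesssim\omega_j^i$ by the Coifman--Rochberg theorem \cite{CR}.

For $y\in\R^3$ let
\[
\Phi_i(y)=\int\prod_j\omega_j^i(x-y_j)\,dx,\qquad d(y)=\max_{j,l}|y_j-y_l| .
\]
The function $\Phi_i$ is continuous, is $\lesssim1$, depends only on the differences $y_j-y_l$, and tends to $0$ as $d(y)\to\infty$. Since each $a_j<1$, we have $\Phi_i(0)\simeq\delta_i^a$. So there is a compact interval $I_i\subset(0,\infty)$ such that $\Phi_i(y)\le2\Phi_i(0)$ whenever $d(y)\notin I_i$.

Put $\omega_{j,i}=\rho_i^{1/p_j}\omega_j^i(\rho_i\,\cdot)$ and $\beta_{j,i}=\rho_i^{1/p_j}\beta_j^{\delta_i}(\rho_i\,\cdot)$. Choose $\rho_i\ge2^i$ inductively, so large that:
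\begin{itemize}
\item the intervals $\rho_i^{-1}I_i$ are disjoint;
\item $\sup_y\int\prod_j\omega_{j,i_j}(x-y_j)\,dx\le2^{-i}$ whenever $i_0,i_1,i_2$ have maximum $i$ and are not all equal.
\end{itemize}
The second condition can be met because the supremum tends to $0$ as $\rho_i\to\infty$. This is clear for bounded functions of compact support, and follows in general by approximation in $L^{p_j}$.

Let $W_j=\sum_i\omega_{j,i}$. Its integrals over unit intervals are $\lesssim\sum_i\rho_i^{1/p_j-a_j}<\infty$. Also $M_{r_j}W_j\lesssim W_j$, and
\[
\sup_y\int\prod_jW_j(x-y_j)\,dx\lesssim1+\sup_y\sum_i\Phi_i(\rho_iy)\lesssim1+\sum_i\delta_i^a<\infty .
\]
Let $\|f\|_{Z_j}$ be the infimum of $\sum_lc_l$ over all finite sums with $|f|\le\sum_lc_lW_j(\cdot-y_l)$ and $c_l\ge0$. Put $\X_j=Z_j''$, a translation invariant Banach function space. By the Lorentz--Luxemburg theorem \cite[\S71]{Zaa},
\[
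\|f\|_{\X_j}=\inf\Big\{\sup_n\|f_n\|_{Z_j}:0\le f_n\uparrow|f|\Big\}.
\]
The two hypotheses in (d) hold for the $Z_j$, and they pass to the $\X_j$ by monotone convergence.

Take independent random signs $\epsilon_{1,i},\epsilon_{2,i}$, and put $\epsilon_{0,i}=\epsilon_{1,i}\epsilon_{2,i}$. The functions $f_j=\sum_{i\le n}\epsilon_{j,i}\beta_{j,i}$ satisfy $\|f_j\|_{\X_j}\le1$, whereas
\[
\mathbb E\int f_0\,BH(f_1,f_2)=\sum_{i\le n}\int\beta_{0,i}\,BH(\beta_{1,i},\beta_{2,i})\gtrsim\sum_{i\le n}\delta_i^2\longrightarrow\infty .
\]
So (d) fails for $BH$ and $BH^*$. For $BM$, take all signs positive and use monotonicity. \qed

\subsection{Proof of Theorem~\ref{thm:char}}
Assume (c). By Lemma~\ref{lem:known}(iv), some $M_r$ with $r>1$ is bounded on both $\X$ and $\X'$. Theorem~\ref{thm:sparse}, with $r_0=r_1=r$ and $r_2$ large, gives
\[
\int BH^*(f_1,f_2)|f_0|\lesssim\|f_2\|_{L^\infty}\int M_rf_1\,M_rf_0\lesssim\|f_2\|_{L^\infty}\|f_1\|_\X\|f_0\|_{\X'} .
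\]
Since $\X=\X''$, this is (b). Clearly (b) implies (a). Assume (a), take $f_2=\1_{[-R,R]}$, and let $R\to\infty$. By the Fatou property the Hilbert transform is bounded on $\X\cap L_c^\infty$, and Lemma~\ref{lem:known}(v) gives (c). \qed

\subsection{Proof of Theorem~\ref{thm:noMuck}}
Let $p_0=p'$, $b_j=1/(2p_j')$ and $1/r_j=1/p_j+b_j$. Then $\sum b_j=1$, $r_j>1$ and $\sum1/r_j=2$. With $E=\{4^k:k\in\Z\}$ put
\[
u_0(x)=|x|^{b_0},\qquad u_j(x)=\min\Big\{1,\frac{\dist(x,(-1)^jE)}{|x|}\Big\}^{b_j}\quad(j=1,2),\qquad w_j=\frac{u_j}{u_{j+1}} .
\]
For every interval $I$, with normalized measure,
\[
\|u_j^{-1}\|_{L^{1/b_j,\infty}(I)}\lesssim1/\sup_Iu_j .
\]
This is immediate for a power of the distance to one point, and so for $j=0$. For $j=1,2$ and $\dist(0,I)\ge|I|$, the factor $|x|$ is essentially constant on $I$ and only $O(1)$ points of $(-1)^jE$ matter. If $\dist(0,I)<|I|$, then $\sup_Iu_j\simeq1$, and a geometric series gives $|\{x\in I:u_j^{1/b_j}<\tau\}|\lesssim\tau|I|$.

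It follows that $\prod_j\|w_j^{-1}\|_{L^{1/b_j,\infty}(I)}\lesssim1$. For $|I|=t$, the convolution and H\"older inequalities in Lorentz spaces \cite{ON} give
\[
\int_IA_t(f_1,f_2)|f_0|\lesssim|I|\prod_j\|f_j\|_{L^{r_j,p_j}(3I)}\lesssim|I|\prod_j\langle f_jw_j\rangle_{3I,p_j}.
\]
Sum over a tiling of $\R$ and use H\"older's inequality. This bounds $A_t$ uniformly in $t$.

Now let
\[
f_1=\sum_{k=2}^n4^{kb_1}\1_{\{|x+4^k|\le2\}},\qquad f_2=\sum_{k=2}^n4^{k(1-b_1)}\1_{\{|x-4^k|\le2\}}.
\]
Then $\|f_jw_j\|_{L^{p_j}}\lesssim n^{1/p_j}$. On $(0,1]$ we have $BH(f_1,f_2)\gtrsim n$ and $w_1w_2\ge1$. Boundedness of $BH$ would give $n\lesssim n^{1/p}$, which is false because $p>1$. \qed

\section{Applications}\label{sec:app}

We prove Theorem~\ref{thm:app}. By \cite[Theorem 1.6]{Cao}, a bilinear operator with the weighted bounds of Lemma~\ref{lem:known}(ii) has all its iterated $\mathrm{BMO}$ commutators bounded on admissible pairs. We obtained those weighted bounds for $BH$ in the proof of Theorem~\ref{thm:main}.

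For the second assertion, take $1/r_j$ slightly larger than $1/p_j$ for $j=1,2$, and take $s$ slightly larger than $\max\{1,p\}$. Then $(\vec r,s)\prec\vec p$, and $\sum_j1/r_j$ is close to $\max\{1,1/p\}<2$. Apply Theorem~\ref{thm:main}(c) with $w_1=w_2=1$. \qed

\begin{thebibliography}{99}
\bibitem{AG} N. J. Alves and L. Grafakos, \emph{The endpoint behavior of the bilinear Hilbert transform}, arXiv:2611.11401.
\bibitem{Cao} M. Cao, \emph{Multilinear extrapolation on Banach function spaces}, arXiv:2610.35364.
\bibitem{CMS} R. R. Coifman, Y. Meyer and E. M. Stein, \emph{Some new function spaces and their applications to harmonic analysis}, J. Funct. Anal. 62 (1985).
\bibitem{CR} R. R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980).
\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{Extremal results in sparse pseudorandom graphs}, Adv. Math. 256 (2014).
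\bibitem{CDO} A. Culiuc, F. Di Plinio and Y. Ou, \emph{Domination of multilinear singular integrals by positive sparse forms}, J. Lond. Math. Soc. 98 (2018).
\bibitem{DT} F. Di Plinio and C. Thiele, \emph{Endpoint bounds for the bilinear Hilbert transform}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{Dur} P. Durcik, \emph{An $L^4$ estimate for a singular entangled quadrilinear form}, Math. Res. Lett. 22 (2015).
\bibitem{Hu} B. Hu, \emph{Weak $L^{2/3}$ bounds for the bilinear Hilbert transform}, arXiv:2611.13598.
\bibitem{KLM} Z. Kelley, S. Lovett and R. Meka, \emph{Explicit separations between randomized and deterministic number-on-forehead communication}, STOC 2024.
\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, FOCS 2023.
\bibitem{KTZ} V. Kova\v c, C. Thiele and P. Zorin-Kranich, \emph{Dyadic triangular Hilbert transform of two general functions and one not too general function}, Forum Math. Sigma 3 (2015).
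\bibitem{Lac} M. T. Lacey, \emph{The bilinear maximal functions map into $L^p$ for $2/3<p\le1$}, Ann. of Math. 151 (2000).
\bibitem{LT} M. T. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. 149 (1999).
\bibitem{LO} A. K. Lerner and S. Ombrosi, \emph{A boundedness criterion for general maximal operators}, Publ. Mat. 54 (2010).
\bibitem{LMO} K. Li, J. M. Martell and S. Ombrosi, \emph{Extrapolation for multilinear Muckenhoupt classes and applications}, Adv. Math. 373 (2020).
\bibitem{MTT} C. Muscalu, T. Tao and C. Thiele, \emph{Multi-linear operators given by singular multipliers}, J. Amer. Math. Soc. 15 (2002).
\bibitem{Nie19} Z. Nieraeth, \emph{Quantitative estimates and extrapolation for multilinear weight classes}, Math. Ann. 375 (2019).
\bibitem{Nie} Z. Nieraeth, \emph{The Muckenhoupt condition}, arXiv:2405.20907.
\bibitem{ON} R. O'Neil, \emph{Convolution operators and $L(p,q)$ spaces}, Duke Math. J. 30 (1963).
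\bibitem{OAI} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint, September 2026, github.com/openai/math.
\bibitem{Zaa} A. C. Zaanen, \emph{Integration}, North-Holland, 1967.
\end{thebibliography}
\end{document}
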